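\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathit{OPT}}
\DeclareMathOperator{\ranking}{Ranking}
\DeclareMathOperator{\best}{top}

\title{On the Randomness Needed for\\ Optimal Online Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ranking algorithm for online bipartite matching attains the optimal
competitive ratio $1-1/e$ by drawing a random permutation of the $n$ offline
vertices, while no deterministic algorithm does better than $1/2$. About
$\log\log n$ random bits are known to be necessary and sufficient for moving
slightly past $1/2$. For ratios near $1-1/e$, however, the best known upper
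bound was $O(\log n)$ bits. We close this exponential gap by giving a
$(1-1/e-\eps)$-competitive algorithm that uses $\log\log n+O(\log(1/\eps))$
random bits. Both terms are necessary. In particular, for every fixed ratio
strictly between $1/2$ and $1-1/e$, the randomness complexity and the advice
complexity of the problem are $\log\log n+O(1)$, and this bound is attained in
polynomial time. The upper bound also holds with vertex weights. Our algorithm
simulates several copies of Ranking and confines each arriving vertex to a
short list of neighbors that does not depend on the random bits. Its analysis
makes use of a new reduction from arbitrary graphs to graphs of bounded degree.
\end{abstract}

\section{Introduction}

Online bipartite matching is the basic model for allocating a fixed inventory
to requests that arrive over time, and much of the theory of online
advertising has grown out of it. (See \cite{HTW24} for a survey.) A set $V$ of
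$n$ \emph{bidders} is known in advance. \emph{Keywords} arrive one at a time,
and each must at once be matched to a free adjacent bidder or be discarded.
The greedy algorithm finds a matching of at least half the optimal size, and
no deterministic algorithm can promise more. The Ranking algorithm of Karp,
Vazirani, and Vazirani \cite{KVV90} orders the bidders at random and gives each
keyword to its first free neighbor. Its competitive ratio is $1-1/e$, which is
the best possible.

Randomness is therefore essential, and Ranking consumes $\Theta(n\log n)$ bits
of it. We ask how many bits the optimal ratio really requires. The question has
a purely deterministic form. An algorithm with $b$ random bits builds $K=2^b$
matchings in parallel, in full view of the adversary, and is judged by their
average size. If it is judged by the largest of them, we obtain the model of
online computation with $b$ bits of \emph{advice}.

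The answer is known at one end of the range. Beating $1/2$ by a constant takes
$(1-o(1))\log\log n$ bits \cite{PB19}, and $(1+o(1))\log\log n$ bits are enough
for a ratio of about $0.536$ \cite{BNW23}. For ratios approaching $1-1/e$, the
best upper bound that we know of is $O(\log n)$ bits, for advice as well as for
randomness, and it is nonconstructive \cite{BKKK11,DKR16,PB19}. Thus it was
open whether the optimal ratio needs polynomially many parallel matchings or
only logarithmically many.

Our approach resembles the RankingSimulate algorithm of Azar, Birnbaum, Karlin,
and Nguyen \cite{ABKN09}, which was designed for second-price auctions. It sets
aside two bidders for each keyword and tosses a coin to decide which of them is
matched. The coins have no influence on which bidders are set aside, so the
execution can be identified with a run of Ranking on an auxiliary graph. In that
algorithm the chosen pair still depends on the random ranking. We
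choose for each keyword a \emph{shortlist} of bidders
that depends on no random bits at all. The keyword is copied $K$ times, each
copy consults its own ranking to choose from the common shortlist, and the
random bits only decide which copy is real.

For example, suppose that three bidders $a,b,c$ are adjacent to a keyword and
are free in each of three matchings, whose rankings are $abc$, $bca$, and
$cab$. The shortlist $\{a\}$ is a poor one, since $c$ is preferred to it in two
of the three matchings. With the shortlist $\{a,b\}$, the copies of the keyword
go to $a$, $b$, and $a$, and the omitted bidder would have won only once. We
will use shortlists of constant size for which every omitted bidder would have
won in only a small fraction of the matchings.

\subsection{Our Results}

We begin with two lower bounds (Section~\ref{sec:lower}), which fix the target.
Any constant ratio above $1/2$ requires $\log\log n-o(1)$ bits, even of advice.
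For $\eps\ge 1/n$, the ratio $1-1/e-\eps$ requires $\log(1/\eps)-O(1)$ random
bits. Both come from short versions of known adversaries.

Our main result is that nothing more is needed: there is a
$(1-1/e-\eps)$-competitive algorithm that uses
\[
  \log\log n+O(\log(1/\eps))
\]
random bits (Theorem~\ref{thm:main}). This determines the randomness complexity
of the ratio $1-1/e-\eps$ up to a constant factor for all
$1/n\le\eps\le 1/10$. For every fixed ratio in $(1/2,1-1/e)$, it determines
both the randomness complexity and the advice complexity up to an
\emph{additive} constant. It also shows that $(1+o(1))\log\log n$ bits suffice
for the ratio $1-1/e-o(1)$.

The proof has two parts. In Section~\ref{sec:shortlists}, we show that a family
of rankings that works on graphs of bounded degree can be made to work on all
graphs by means of shortlists. In Section~\ref{sec:families}, we find such
families with $O(\log n)$ members. A random family gives the bound above, and
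leads to an algorithm that runs in polynomial time once it is supplied with a
fixed table of rankings. An explicit family gives a polynomial-time algorithm
with no table that uses $\log\log n+O_\eps(1)$ bits
(Theorem~\ref{thm:explicit}). In Appendix~\ref{app:models}, we extend the first
of these bounds to vertex weights and to the fully online model.

\begin{table}[h]
\small
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Competitive ratio & Previous upper bound & This paper\\
\hline
$1/2+\Omega(1)$, up to about $0.536$ & $(1+o(1))\log\log n$ \cite{BNW23}
  & $\log\log n+O(1)$\\
\hline
$1-1/e-\eps$ & $O_\eps(\log n)$ \cite{BKKK11,PB19}
  & $\log\log n+O(\log(1/\eps))$\\
\hline
$1-1/e-\eps$, polynomial time & $O_\eps(n)$ \cite{DKR16}
  & $\log\log n+O_\eps(1)$\\
\hline
\end{tabular}
\caption{\small The number of random bits that suffice for online bipartite
matching. In every row, $\log\log n-o(1)$ bits are necessary.}
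\end{center}
\end{table}

\subsection{Related Work}

The analysis of Ranking was corrected and simplified in
\cite{GM08,BM08,DJK13}, and extended to vertex weights by Aggarwal et
al.~\cite{AGKM11}. D\"urr, Konrad, and Renault \cite{DKR16} approach $1-1/e$
with a constant number of random bits per bidder. The $O(\log n)$ bound comes
from sampling a few deterministic algorithms and taking a union bound over all
inputs, following B\"ockenhauer et al.~\cite{BKKK11}. Beyond $1-1/e$ the picture
changes, and linearly many advice bits are required \cite{Mik16}; see
\cite{Cho26} for recent bounds of this kind for AdWords.

Several of our tools come from elsewhere. The existence of good shortlists is a
result about committee elections \cite{CJMW20,JMW20,CLRVW25}. We reprove it
along the lines of Jiang, Munagala, and Wang \cite{JMW20}, because we need a
deterministic polynomial-time construction with one additional property. Mihail
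and Tr\"obst \cite{MT24} observed that the size of Ranking's matching is
concentrated, by a bounded-differences argument that we also use. Our explicit
family rests on the fact that greedy algorithms with random priorities are
local on graphs of bounded degree, as in Nguyen and Onak \cite{NO08}. The
adversaries of Section~\ref{sec:lower} follow Pena and Borodin \cite{PB19} and
Kalyanasundaram and Pruhs \cite{KP00}.

The closest earlier work is that of Buchbinder, Naor, and Wajc \cite{BNW23}.
They design fractional algorithms that split each keyword between at most two
bidders, round them without loss, and implement the rounding with limited
independence. This is what makes $\log\log n$ bits possible, but the ratio is
then that of the restricted fractional algorithm. We do not round a fractional
solution. Instead we keep Ranking itself and make its input sparse. The new
step is to show that this can be done online and deterministically, for any
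family of rankings, at a small cost in the ratio.

\section{Model and Notation}\label{sec:model}

Fix a set $V$ of $n\ge2$ bidders. An \emph{instance} is a bipartite graph
$G=(U\cup V,E)$ together with an arrival order on the keywords $U$. The
neighborhood $N(u)$ is revealed when $u$ arrives, and the number of keywords is
arbitrary and unknown. We write $\OPT(G)$ for the size of a maximum matching
and $\|G\|$ for the number of edges. Logarithms are in base $2$, and
$[K]=\{1,\dots,K\}$.

An algorithm with $b$ bits is a list of $K=2^b$ deterministic online
algorithms. It is \emph{$\rho$-competitive with random bits} if, on every
instance $G$, the average size of their matchings is at least $\rho\,\OPT(G)$.
It is \emph{$\rho$-competitive with advice} if the largest of their matchings
has at least this size. Let $R(n,\rho)$ and $A(n,\rho)$ be the least values of
$b$ that suffice in the two cases. Clearly $A(n,\rho)\le R(n,\rho)$.

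An \emph{ordered graph} is a graph with a linear order on its edges. Its
\emph{greedy matching} is obtained by scanning the edges in order and accepting
each one whose ends are both free. A \emph{ranking} $\sigma$ is a linear order
on $V$. We denote by $\ranking(G,\sigma)$ the greedy matching when the edges are
sorted by the arrival of their keyword, with ties broken by the rank of their
bidder. Let $r(G)=\E|\ranking(G,\sigma)|$ for a uniformly random $\sigma$.

\begin{theorem}[Karp, Vazirani, and Vazirani \cite{KVV90}; see \cite{DJK13}]
\label{thm:kvv}
For every instance $G$, we have $r(G)\ge(1-1/e)\OPT(G)$.
\end{theorem}

We need two standard properties of Ranking. Versions of both appear in
\cite{KVV90,ABKN09}.

\begin{lemma}\label{lem:dual}
The matching $\ranking(G,\sigma)$ is also produced by taking the bidders in the
order $\sigma$ and matching each to its earliest free keyword, if it has one.
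\end{lemma}
\begin{proof}
By induction along the edge order, the greedy matching is the only matching in
which every omitted edge meets an earlier edge of the matching. It therefore
depends only on the relative order of edges that share a vertex. Sorting by
arrival and then by rank orders such pairs in the same way as sorting by rank
and then by arrival.
\end{proof}

\begin{lemma}\label{lem:stable}
Suppose that two ordered graphs become identical when the edges at some vertex
$x$ are deleted. Then the sizes of their greedy matchings differ by at most
$1$, and their sets of matched vertices differ in at most $2$ vertices.
\end{lemma}
\begin{proof}
Let $M$ be the greedy matching of either graph, and let $M'$ be that of the
common graph without the edges at $x$. Scan the edges of the former graph twice
in parallel, once as usual and once with $x$ marked as taken from the start.
The scans produce $M$ and $M'$. We claim that their sets of taken vertices
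always differ in exactly one vertex. This holds initially, and it is preserved
by an edge that both scans accept or both reject. If only one scan accepts an
edge, then one end is the exceptional vertex and the other end is free in both
scans. Afterwards the first end is taken in both scans, and the second end is
the exceptional vertex.

At the end we have $2|M|=2|M'|+1\pm1$, so $|M|-|M'|\in\{0,1\}$. Moreover, the
vertex set of $M$ differs in one vertex from that of $M'$ together with $x$.
Since $M'$ is the same for both graphs, the lemma follows.
\end{proof}

\noindent
In particular, Lemma~\ref{lem:stable} applies to Ranking when one edge is
deleted, and when one bidder is moved to a new position in the ranking.

\section{Lower Bounds}\label{sec:lower}

In this section, we play against $K$ deterministic algorithms at once, and we
call their matchings $M_1,\dots,M_K$. The instance depends on these algorithms
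but not on which of them is selected, so the adversary is oblivious.

\begin{theorem}\label{thm:lower1}
Let $0<\gamma\le1/2$. If $K$ deterministic algorithms form a
$(1/2+\gamma)$-competitive algorithm with advice, then $K2^K\ge\gamma n$.
Hence $A(n,1/2+\gamma)\ge\log\log n-o(1)$ for every fixed $\gamma$.
\end{theorem}
\begin{proof}
All bidders start out \emph{active}. The \emph{pattern} of a bidder is the set
of indices $k$ for which it is matched in $M_k$. As long as some $K+1$ active
bidders have the same pattern $P$, present a keyword adjacent to exactly these
bidders. At least one of them is chosen by none of the algorithms. Retire such
a bidder, and never use it again.

Let $s$ be the number of keywords. At most $K2^K$ bidders remain active, so
$s\ge n-K2^K$. Pairing each keyword with the bidder retired in its step shows
that $\OPT=s$. Fix $k$, and let $s_k$ be the number of steps in which $k\in P$.
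The keywords of these steps are unmatched in $M_k$, so $|M_k|\le s-s_k$.
Exactly $s_k$ retired bidders are matched in $M_k$, so $|M_k|\le s_k+n-s$.
Adding the two bounds gives $|M_k|\le n/2$. If $K2^K<\gamma n$, then the ratio
is less than $1/(2-2\gamma)\le1/2+\gamma$.
\end{proof}

The next bound shows that the dependence on $\eps$ cannot be avoided either.

\begin{theorem}\label{thm:lower2}
If $K$ deterministic algorithms form a $(1-1/e-\eps)$-competitive algorithm
with random bits, where $\eps\ge1/n$, then $K\ge1/(34\eps)$.
\end{theorem}
\begin{proof}
The \emph{load} of a bidder is the number of matchings that use it. Repeat the
following $n$ times: present a keyword adjacent to all active bidders, and then
retire an active bidder of least load. Then $\OPT=n$, and the loads
$\ell_1,\dots,\ell_n$ of the retired bidders are nondecreasing. Let $n_i$ be the
number of $j$ with $\ell_j\ge i$, and let
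$S_i=n_1+\dots+n_i=\sum_j\min\{\ell_j,i\}$.

If $n_i>0$, then after keyword number $n+1-n_i$ every active bidder has load at
least $i$. The total load at that time is at least $S_i$, so
$S_i\le K(n+1-n_i)$. This inequality is trivial if $n_i=0$. Substituting
$n_i=S_i-S_{i-1}$ gives $S_i\le\frac{K}{K+1}(n+1+S_{i-1})$. By induction, the
average size of the matchings is
\[
  \frac{S_K}{K}\le(n+1)\left(1-\Bigl(1+\frac1K\Bigr)^{-K}\right)
  \le(n+1)\left(1-\frac1e-\frac1{17K}\right),
\]
where we used $K\ln(1+1/K)\le1-1/(6K)$ and $6e<17$. Hence
$1/(17K)\le\eps+1/n\le2\eps$.
\end{proof}

\section{Ranking with Shortlists}\label{sec:shortlists}

In this section, we reduce arbitrary instances to instances of bounded degree.
We first describe the shortlists, and then the algorithm that uses them.

\subsection{Choosing a Shortlist}

Let $N$ be a finite set of bidders, and let $\bot$ be a symbol that stands for
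remaining unmatched. Suppose that we are given $K$ linear orders on
$N\cup\{\bot\}$. For $C\subseteq N$, let $\best_k(C)$ be the best element of
$C\cup\{\bot\}$ in the $k$-th order. We say that a bidder $v$ \emph{beats $C$
at $k$} if $v$ is strictly better than $\best_k(C)$ in that order. Let
$\beta(v,C)$ be the fraction of indices $k$ at which $v$ beats $C$.

For a parameter $0<\eta\le1/2$, put
\begin{equation}\label{eq:params}
  d=\lceil12/\eta\rceil,\qquad D=d\lceil\log(4/\eta)\rceil,\qquad
  \Delta=\lceil4D/\eta\rceil+1 .
\end{equation}
These numbers depend on neither $n$ nor $K$. The following lemma is proved in
Appendix~\ref{app:shortlist}.

\begin{lemma}\label{lem:shortlist}
There is a set $C\subseteq N$ such that
\begin{itemize}
\item[(i)] $|C|\le D$;
\item[(ii)] $\beta(v,C)\le\eta$ for every $v\in N$; and
\item[(iii)] every $v\in C$ equals $\best_k(C)$ for at least $\eta K/(4D)$
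indices $k$.
\end{itemize}
It can be found deterministically in time polynomial in $|N|$, $K$, and
$1/\eta$.
\end{lemma}

\subsection{The Algorithm}

The algorithm, which we call ShortlistRanking, is specified by $\eta$ and by a
fixed family of rankings $\Sigma=(\sigma_1,\dots,\sigma_K)$, where $K$ is a
power of two.

\begin{center}
\small
\fbox{\begin{tabular}{l}
{\bf ShortlistRanking Algorithm:}\\
\hline
\emph{Initialization:}\\
Set the matchings $M_1,\dots,M_K$ to $\emptyset$.\\
Choose an index $k^*\in[K]$ uniformly at random.\\
\hline
\emph{Online Matching:}\\
When keyword $u$ arrives:\\
\hspace{.2in}For each $k$, order $N(u)\cup\{\bot\}$ as follows:\\
\hspace{.4in}first the bidders that are free in $M_k$, according to $\sigma_k$,\\
\hspace{.4in}then $\bot$, and then the other bidders.\\
\hspace{.2in}Compute a shortlist $C_u$ for these $K$ orders by
Lemma~\ref{lem:shortlist}.\\
\hspace{.2in}For each $k$ with $\best_k(C_u)\ne\bot$, add the edge
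$(u,\best_k(C_u))$ to $M_k$.\\
\hspace{.2in}Match or discard $u$ as in $M_{k^*}$.
\end{tabular}}
\end{center}

\noindent
The algorithm uses $\log K$ random bits, and neither the shortlists nor the
matchings $M_k$ depend on them. We require the following property of $\Sigma$.

\begin{definition}
A family $\Sigma$ is {\bf $(\Delta,\delta)$-representative} if every instance
$F$ on $V$ of maximum degree at most $\Delta$ satisfies
\begin{equation}\label{eq:rep}
  \frac1K\sum_{k=1}^K|\ranking(F,\sigma_k)|\ \ge\ r(F)-\delta\|F\| .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:reduction}
If $\Sigma$ is $(\Delta,\delta)$-representative, then ShortlistRanking is
$(1-1/e-\eta-\delta\Delta)$-competitive on all instances.
\end{theorem}

Fix an instance $G$ and a maximum matching $O$ of $G$. Let $H$ be the subgraph
that joins each keyword $u$ to the bidders in $C_u$. By construction,
$M_k=\ranking(H,\sigma_k)$. It would not be enough to apply (\ref{eq:rep}) to
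$H$, since $H$ may have a much smaller maximum matching than $G$. We apply it
instead to
\[
  F=H\cup O ,
\]
with the arrival order of $G$. The algorithm never constructs this graph. The
next two lemmas show that $F$ is sparse and that the algorithm nearly simulates
Ranking on it.

\begin{lemma}\label{lem:sparse}
The graph $F$ has maximum degree at most $\Delta$, and $\|F\|\le\Delta|O|$.
\end{lemma}
\begin{proof}
By (i), keywords have degree at most $D$ in $H$. By (iii), every edge of $H$
belongs to at least $\eta K/(4D)$ of the matchings $M_k$. A bidder is used at
most once by each matching, so its degree in $H$ is at most $4D/\eta$. For the
same reason, $\|H\|\cdot\eta K/(4D)\le\sum_k|M_k|\le K|O|$. Adding $O$ raises
each degree by at most $1$ and adds at most $|O|$ edges.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $B_k$ be the set of edges $(u,v)\in O$ such that $v$ beats $C_u$ at $k$ when
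$u$ arrives. Then $\ranking(F\setminus B_k,\sigma_k)=M_k$, and every edge of $O$
belongs to $B_k$ for at most $\eta K$ indices $k$.
\end{lemma}
\begin{proof}
The second claim is (ii). For the first, note that no member of $C_u$ beats
$C_u$, so $B_k$ contains no edge of $H$. Suppose that the two matchings agree
before $u$ arrives. The neighbors of $u$ in $F\setminus B_k$ are the members of
$C_u$ and possibly one further bidder $v$, its partner in $O$, which does not
beat $C_u$ at $k$. Such a bidder is either already matched in $M_k$ or is ranked
behind a free member of $C_u$. In neither case does it affect the choice of
Ranking, so the matchings still agree after $u$ is processed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Delete the edges of $B_k$ from $F$ one at a time. By Lemmas~\ref{lem:stable}
and~\ref{lem:compare}, $|M_k|\ge|\ranking(F,\sigma_k)|-|B_k|$, and the average
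of $|B_k|$ is at most $\eta|O|$. By Lemma~\ref{lem:sparse}, inequality
(\ref{eq:rep}) applies to $F$, and so
\[
  \frac1K\sum_{k=1}^K|M_k|\ \ge\ r(F)-\delta\Delta|O|-\eta|O| .
\]
Since $F$ contains $O$, Theorem~\ref{thm:kvv} gives $r(F)\ge(1-1/e)|O|$.
\end{proof}

\noindent
The graph $F$ depends on $\Sigma$. This causes no difficulty, because
(\ref{eq:rep}) is required to hold for all graphs of bounded degree
simultaneously.

\section{Small Families of Rankings}\label{sec:families}

It remains to find representative families of logarithmic size. We give a
random construction in Section~\ref{sec:random} and an explicit one in
Section~\ref{sec:explicit}.

\subsection{A Random Family}\label{sec:random}

We use McDiarmid's inequality \cite{McD89}: if $X$ is a function of $t$
independent random variables, and changing any one of them changes $X$ by at
most $c$, then $\Pr[X\le\E X-\lambda]\le\exp(-2\lambda^2/(tc^2))$ for all
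$\lambda>0$.

\begin{lemma}\label{lem:random}
Let $K\ge\ln(6n)/(2\delta^2)$. With probability at least $1/2$, a family of $K$
independent uniformly random rankings satisfies (\ref{eq:rep}) for every
instance $F$ on $V$.
\end{lemma}
\begin{proof}
Obtain $\sigma_k$ by sorting independent uniform numbers $y_{k,v}\in[0,1]$,
with ties broken in a fixed way. Fix an instance $F$ with $h\ge1$ edges, and let
$X$ be the left side of (\ref{eq:rep}), so that $\E X=r(F)$. At most $h$ bidders
have an edge, so $X$ depends on at most $Kh$ of the numbers $y_{k,v}$. By
Lemma~\ref{lem:stable}, changing one of them changes $X$ by at most $1/K$.
Therefore
\[
  \Pr[X\le r(F)-\delta h]\le\exp(-2\delta^2hK)\le(6n)^{-h} .
\]
Isolated keywords and the names of the keywords are irrelevant. We can thus
describe $F$ by listing its edges in order of arrival, giving for each edge its
bidder and one bit that says whether it begins a new keyword. There are at most
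$(2n)^h$ such descriptions. The probability that (\ref{eq:rep}) fails for some
$F$ is at most $\sum_{h\ge1}3^{-h}=1/2$.
\end{proof}

\noindent
The error in Lemma~\ref{lem:random} is proportional to the number of edges. On
a dense graph it exceeds $\OPT$, which is why the shortlists are needed.
Combining the two gives our main result.

\begin{theorem}\label{thm:main}
For every $n\ge2$ and $0<\eps\le1/2$, there is a $(1-1/e-\eps)$-competitive
algorithm for online bipartite matching that uses
$\log\log n+O(\log(1/\eps))$ random bits.
\end{theorem}
\begin{proof}
Take $\eta=\eps/2$ and $\delta=\eps/(2\Delta)$. By (\ref{eq:params}),
$\Delta=O(\eps^{-2}\log(1/\eps))$. Lemma~\ref{lem:random} provides a
$(\Delta,\delta)$-representative family whose size is a power of two with
\[
  K=O\bigl(\eps^{-6}\log^2(1/\eps)\log n\bigr) .
\]
Fix such a family, which depends only on $V$ and $\eps$, and apply
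Theorem~\ref{thm:reduction}.
\end{proof}

Together with Theorems~\ref{thm:lower1} and~\ref{thm:lower2}, this yields the
following.

\begin{corollary}
For every fixed $\rho$ with $1/2<\rho<1-1/e$, both $R(n,\rho)$ and $A(n,\rho)$
equal $\log\log n+O(1)$. For all large $n$ and all $1/n\le\eps\le1/10$,
\[
  R(n,1-1/e-\eps)=\Theta\bigl(\log\log n+\log(1/\eps)\bigr) .
\]
\end{corollary}

\subsection{An Explicit Family}\label{sec:explicit}

The family in Theorem~\ref{thm:main} can be found by exhaustive search, but we
do not know how to find it deterministically in polynomial time. For fixed
$\eps$ we can avoid the search, at the price of a much larger additive
constant.

\begin{theorem}\label{thm:explicit}
For every fixed $\eps>0$, there is a polynomial-time
$(1-1/e-\eps)$-competitive algorithm for online bipartite matching that uses
$\log\log n+O_\eps(1)$ random bits.
\end{theorem}

\noindent
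With $\eta$ and $\delta$ chosen as before, this follows from
Lemma~\ref{lem:shortlist}, Theorem~\ref{thm:reduction}, and the next lemma.

\begin{lemma}
For fixed $\Delta$ and $0<\delta<1$, a $(\Delta,\delta)$-representative family
can be constructed deterministically in time polynomial in $n$. Its size is a
power of two and is $O(\log n)$.
\end{lemma}
\begin{proof}
Choose an integer $t\ge1$ with $\Delta^{2t}/(t+1)!\le\delta/3$, and put
\[
  s=(\Delta^2+1)^t,\qquad \gamma=\frac{\delta}{3s^2},\qquad
  q=\lceil4^{1/\gamma}\rceil,\qquad \ell=\lceil\log n\rceil .
\]
We first assign to each bidder $v$ a word $c(v)\in[q]^\ell$, so that any two
words agree in at most $\gamma\ell$ positions. A given word agrees in more than
$\gamma\ell$ positions with at most a fraction
$2^\ell q^{-\gamma\ell}\le2^{-\ell}\le1/n$ of all words. Hence the words can be
chosen greedily, by searching through the $q^\ell=n^{O(1)}$ possibilities.

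For each position $j\in[\ell]$ and each permutation $\pi$ of $[q]$, let
$\sigma_{j,\pi}$ sort the bidders by $\pi(c(v)_j)$, with ties broken in a fixed
way. This gives $K_0=\ell\,q!$ rankings. Let $K$ be the least power of two that
is at least $3K_0/\delta$, and form $\Sigma$ by repeating the list cyclically
until it has $K$ entries. The probability of any event changes by at most
$K_0/K\le\delta/3$ when a random member of $\Sigma$ replaces a random
$\sigma_{j,\pi}$.

Now let $F$ have maximum degree at most $\Delta$. Call two bidders
\emph{rivals} if they share a keyword, so that each bidder has at most
$\Delta^2$ rivals. Fix a bidder $v$, and let $W$ be the set of bidders within
$t$ steps of $v$ in the graph of rivals. Then $|W|\le s$. Call a ranking
\emph{shallow} if there is no sequence $v=v_0,v_1,\dots,v_t$ in which each
bidder is a rival of the previous one and is ranked ahead of it. A uniformly
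random ranking fails to be shallow with probability at most
$\Delta^{2t}/(t+1)!\le\delta/3$.

By Lemma~\ref{lem:dual}, the partner of a bidder is determined by the partners
of the rivals ranked ahead of it. For a shallow ranking, this recursion, started
at $v$, never leaves $W$. Hence the event that the ranking is shallow and $v$ is
matched depends only on the order of $W$.

With probability at least $1-s^2\gamma=1-\delta/3$ over $j$, the symbols
$c(w)_j$ for $w\in W$ are distinct. For each such $j$, a random $\pi$ orders $W$
uniformly. Adding up the three errors, we see that $v$ is matched under a random
member of $\Sigma$ with probability at least its probability under a uniform
ranking, minus $\delta$. Summing over the at most $\|F\|$ bidders that have an
edge gives (\ref{eq:rep}).
\end{proof}

\section{Conclusion}

We have shown that, up to an additive constant, any fixed ratio below $1-1/e$
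costs no more random bits than beating the greedy algorithm by a constant. Equivalently,
$\Theta(\log n)$ matchings built deterministically in parallel are necessary
and sufficient for every fixed ratio in $(1/2,1-1/e)$.

Several questions remain. The first is whether $\log\log n+O(\log(1/\eps))$ bits
can be attained in polynomial time without a precomputed table. The second is
the exact number of matchings needed for the ratio $1-1/e-\eps$. For
$\eps\ge1/n$, our bounds place it between $\Omega(\log n+1/\eps)$ and
$O(\eps^{-6}\log^2(1/\eps)\log n)$. Finally, our reduction relies on
Lemma~\ref{lem:stable}, and we do not know an analogue for edge-weighted
matching with free disposal or for AdWords with general bids.

\appendix

\section{Discussion of Related Models}\label{app:models}

In this appendix, we extend Theorem~\ref{thm:main} to two more general models.
In the \emph{vertex-weighted} problem, each bidder $v$ has a known weight
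$w_v>0$, and the value $w(M)$ of a matching is the total weight of its bidders.

\begin{theorem}
For all weights and all $0<\eps\le1/2$, there is a $(1-1/e-\eps)$-competitive
algorithm for vertex-weighted online bipartite matching that uses
$\log\log n+O(\log(1/\eps))$ random bits.
\end{theorem}
\begin{proof}
Let $\tau=\eps/3$ and $g(y)=(1-\tau)e^{y-1}$. Following \cite{AGKM11}, we draw
independent uniform $y_v\in[0,1]$ and rank the bidders by decreasing
\emph{score} $w_v(1-g(y_v))$. The factor $1-\tau$ keeps the score of $v$ in
$[\tau w_v,w_v]$.

We first check, by the argument of \cite{DJK13}, that Ranking with these scores
is $(1-\tau)(1-1/e)$-competitive. When a bidder $v$ is matched, credit
$w_vg(y_v)$ to $v$ and its score to its keyword. Fix an edge $(u,v)$ and all the
numbers except $y_v$. Let $z$ be the credit of $u$ when $v$ is deleted, and let
$\theta$ be the probability that the score of $v$ exceeds $z$. By induction on
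the arrivals, every bidder that is free in the run without $v$ is free in the
run with $v$. Hence $u$ receives at least $z$. Also, $v$ is matched whenever
$y_v<\theta$, because the two runs coincide until $v$ is matched. The expected
credit of $u$ and $v$ together is thus at least $z+w_v\int_0^\theta g(y)\,dy$.
If $\theta=1$, this is at least $(1-\tau)(1-1/e)w_v$. If $\theta<1$, then
$z\ge w_v(1-g(\theta))$, and it is at least $(1-(1-\tau)/e)w_v$. Summing over
the edges of an optimal matching proves the claim.

For $t>0$, let $Z_t(F,\sigma)$ be the number of bidders of weight at least $t$
in $\ranking(F,\sigma)$. The weight of this matching is
$\int_0^\infty Z_t(F,\sigma)\,dt$. Let $F_t$ be the restriction of $F$ to the
bidders of weight at least $\tau t$. Every other bidder is ranked behind all
bidders of weight at least $t$, so Lemma~\ref{lem:dual} gives
\begin{equation}\label{eq:levels}
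  Z_t(F,\sigma)=Z_t(F_t,\sigma) .
\end{equation}
By Lemma~\ref{lem:stable}, deleting an edge or changing one number $y_v$
changes $Z_t$ by at most $2$. By (\ref{eq:levels}), deleting an edge at $v$
changes $Z_t$ only if $t\le w_v/\tau$. It therefore changes the weight of the
matching by at most $2w_v/\tau$.

Let $\eta=\tau\eps/6$ and $\delta=\tau\eps/(3\Delta)$. Draw $K$ independent
rankings as above, where $K$ is the least power of two that is at least
$2\ln(6n^2)/\delta^2$. For fixed $t$ and a fixed instance $F'$ with $h\ge1$
edges, McDiarmid's inequality shows that
\begin{equation}\label{eq:wrep}
  \frac1K\sum_kZ_t(F',\sigma_k)\ \ge\ \E Z_t(F',\sigma)-\delta\|F'\|
\end{equation}
fails with probability at most $\exp(-\delta^2hK/2)\le(6n^2)^{-h}$. There are at
most $n$ nonzero functions $Z_t$ and at most $(2n)^h$ instances, and
$n\sum_{h\ge1}(3n)^{-h}\le1/2$. Hence we can fix a family, which depends on the
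weights, that satisfies (\ref{eq:wrep}) for all $t$ and $F'$.

Run ShortlistRanking with this family. Let $O$ be a matching of maximum weight,
and let $F=H\cup O$. Weighting the count in Lemma~\ref{lem:sparse} gives
$\sum_{(u,v)\in F}w_v\le\Delta\,w(O)$, so
$\int_0^\infty\|F_t\|\,dt\le\Delta\,w(O)/\tau$. Apply (\ref{eq:wrep}) to $F_t$,
use (\ref{eq:levels}), and integrate over $t$. This shows that the average
weight of $\ranking(F,\sigma_k)$ is at least
$((1-\tau)(1-1/e)-\delta\Delta/\tau)\,w(O)$. By Lemma~\ref{lem:compare}, passing
to $M_k$ costs at most $2\eta\,w(O)/\tau$ on average. Each of $\tau$,
$\delta\Delta/\tau$, and $2\eta/\tau$ equals $\eps/3$, and the theorem follows.
\end{proof}

In the \emph{fully online} model \cite{HKT20}, all vertices arrive online and
the graph need not be bipartite. Each vertex has a deadline, by which time all
of its neighbors have arrived. Ranking orders the vertices at random, and at the
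deadline of a free vertex it matches that vertex to its first free neighbor. It
is $0.567$-competitive on bipartite graphs \cite{HPT19} and at least
$0.521$-competitive on general graphs \cite{HKT20}.

\begin{theorem}
Suppose that Ranking is $\rho$-competitive on a class of fully online instances
that is closed under deleting edges, and let $0<\eps\le1/2$. Given a bound $n$
on the number of vertices, the ratio $\rho-\eps$ can be achieved on this class
with $\log\log n+O(\log(1/\eps))$ random bits.
\end{theorem}
\begin{proof}
Name the vertices by their order of arrival, and orient each edge toward the end
with the later deadline. Then Ranking produces the greedy matching when the
edges are sorted by the deadline of the tail and then by the rank of the head.
Lemma~\ref{lem:stable} was proved for arbitrary graphs, so it still applies.
The run on an instance with $h$ edges is determined by the ranking and by the
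list of oriented edges in order of deadline. There are at most $n^{2h}$ such
lists, and only the ranks of the at most $h$ heads matter. Hence the proof of
Lemma~\ref{lem:random} gives (\ref{eq:rep}) for all instances once
$K\ge\ln(3n^2)/(2\delta^2)$.

At the deadline of $u$, run the step of ShortlistRanking with $N(u)$ equal to
the set of out-neighbors of $u$, placing $\bot$ first in the $k$-th order if $u$
is already matched in $M_k$. The proofs of Lemma~\ref{lem:compare} and of the
bound $\|F\|\le\Delta|O|$ are unchanged. Since $F$ is a subgraph of the input
that contains $O$, we have $r(F)\ge\rho|O|$. As in Theorem~\ref{thm:reduction},
the ratio is at least $\rho-\eta-\delta\Delta$, and we take $\eta=\eps/2$ and
$\delta=\eps/(2\Delta)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:shortlist}}\label{app:shortlist}

We may assume that $N\ne\emptyset$. The proof first finds a list that does well
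against one distribution of challengers, then a sequence of lists that does well
on average against every challenger, and finally a single list. The first two
steps give a stable lottery in the sense of \cite{CJMW20}, and the last is a
simple form of the rounding in \cite{JMW20}.

\begin{lemma}\label{lem:copies}
For every probability distribution $p$ on $N$, one can find deterministically a
set $C$ with $|C|\le d$ and $\sum_vp(v)\beta(v,C)\le1/d$.
\end{lemma}
\begin{proof}
Draw $d+1$ independent bidders $X_0,\dots,X_d$ from $p$. In each of the $K$
orders, at most one of the draws is strictly better than all the others. By
symmetry, $\E\,\beta(X_0,\{X_1,\dots,X_d\})\le1/(d+1)$. Now fix
$X_1,\dots,X_d$ one at a time by the method of conditional expectations. If the
first $j$ choices form the set $C'$, then the conditional expectation is
\[
  \frac1K\sum_{k=1}^K\ \sum_{v\text{ beats }C'\text{ at }k}
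  p(v)\,q_k(v)^{\,d-j} ,
\]
where $q_k(v)$ is the probability under $p$ of the bidders that are strictly
worse than $v$ in the $k$-th order. This can be evaluated in polynomial time.
\end{proof}

\begin{lemma}\label{lem:lottery}
Let $T=d\lceil\log(2|N|)\rceil$. One can find deterministically sets
$C_1,\dots,C_T$, each of size at most $d$, such that
$\sum_{t=1}^T\beta(v,C_t)\le3T/d$ for every $v\in N$.
\end{lemma}
\begin{proof}
Start with weight $1$ on every bidder. In round $t$, obtain $C_t$ from
Lemma~\ref{lem:copies} with $p$ proportional to the weights, and then multiply
the weight of each $v$ by $1+\beta(v,C_t)$. The total weight grows by a factor
of at most $1+1/d$ in each round. Since $1+x\ge2^x$ for $0\le x\le1$, every $v$
satisfies
\[
  \sum_{t=1}^T\beta(v,C_t)\le\log\bigl(|N|(1+1/d)^T\bigr)
  \le\frac Td+\frac{T\log e}{d}\le\frac{3T}{d} .
\]
The weights are rational with denominator $K^T$, so all computations take
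polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shortlist}]
Take the sets of Lemma~\ref{lem:lottery}. For each $k$, let $m_k$ be a median of
$\best_k(C_1),\dots,\best_k(C_T)$ in the $k$-th order. Thus at least $T/2$ of
these elements are no worse than $m_k$, and at least $T/2$ are no better. Say
that a set \emph{serves} $k$ if its top element in the $k$-th order is no worse
than $m_k$.

Each index is served by at least half of the sets $C_t$. By averaging, for any
collection of indices there is a $C_t$ that serves at least half of them. Choose
such a set for the indices not yet served, $\lceil\log(4/\eta)\rceil$ times, and
let $C'$ be the union of the chosen sets. Then $|C'|\le D$, and $C'$ serves all
but at most $\eta K/4$ indices.

Suppose that $v$ beats $C'$ at an index $k$ that $C'$ serves. Then $v$ is
strictly better than $m_k$, so it beats at least $T/2$ of the sets $C_t$ at $k$.
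By Lemma~\ref{lem:lottery}, the number of such indices is at most
\[
  \frac2T\cdot K\sum_{t=1}^T\beta(v,C_t)\le\frac{6K}{d}\le\frac{\eta K}{2} .
\]
Adding the unserved indices gives $\beta(v,C')\le3\eta/4$ for every $v\in N$.

Finally, obtain $C$ from $C'$ by deleting every bidder that equals
$\best_k(C')$ for fewer than $\eta K/(4D)$ indices $k$. Property (i) is
immediate. The top element changes for at most $\eta K/4$ indices, so
$\beta(v,C)\le\beta(v,C')+\eta/4\le\eta$, which is (ii). A bidder that is not
deleted remains on top wherever it was on top before, which gives (iii).
\end{proof}

\end{document}
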